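\documentclass[12pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,paralist}
\usepackage[headings]{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\et}{\textit{\'et}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fr}{Fr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Local asphericity for the tame topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
 We prove that the local rings of a variety over a field of characteristic $p>0$ are $K(\pi,1)$ spaces for the tame topology.
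 In particular, the tame cohomology of a function field is the cohomology of its tame Galois group.
 The main step is to kill the mod~$p$ \'etale cohomology of a projective variety without introducing wild ramification.
\end{abstract}

\maketitle

\section{Introduction}

Let~$X$ be a connected noetherian scheme over a field~$k$ of characteristic $p>0$.
The tame site of~$X$ over~$k$ (see \cite{HS21}, and \cite{Hue21} for an adic version) provides cohomology groups to go with the tame fundamental group of \cite{KS10}.
For a finite $\pi_1^t(X)$-module~$M$ the two are linked by homomorphisms
\[
 H^i(\pi_1^t(X),M) \longrightarrow H^i_t(X,M).
\]
We call~$X$ a \emph{tame $K(\pi,1)$} if these are bijective for all~$i$ and~$M$.

For the \'etale topology such spaces are plentiful.
Artin showed that they form a basis of the topology of a smooth complex variety (\cite{SGA4}, Expos\'e~XI), and Achinger showed that every connected affine $\F_p$-scheme is one (\cite{Ach17}).
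Achinger's theorem depends on wild coverings and its tame analogue is false.
For example, over an algebraically closed field the complement of the diagonal in $\P^1\times\P^1$ contains~$\A^2$, so its tame fundamental group is trivial.
But it has nonzero~$H^2$ with coefficients prime to~$p$.

This leaves the question whether varieties are at least locally aspherical in the tame topology.
For curves the answer is yes, because the tame fundamental group of a smooth affine curve over an algebraically closed field is projective (\cite{ESS22}).
For coefficients prime to~$p$ one can use the norm residue theorem.
For $p$-torsion coefficients the question has, as far as we know, been open in every dimension $\ge 2$, already for function fields.
We answer it for all~$p$ and in all dimensions, without using resolution of singularities.

\begin{theorem} \label{intro_main}
 Let~$R$ be a reduced semilocal ring, essentially of finite type over~$k$, with connected spectrum.
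 Then $\Spec R$ is a tame $K(\pi,1)$.
\end{theorem}

For a function field~$K$ over~$k$ the tame fundamental group is the Galois group~$G_K^t$ of the maximal extension of~$K$ that is tamely ramified at all valuations over~$k$.
If~$k$ is separably closed, the theorem implies that the cohomological dimension of~$G_K^t$ is the transcendence degree of~$K$ (Corollary~\ref{cd}).

The difficulty at~$p$ is that $H^i_t(\Spec R,\Z/p)$ is a global invariant: its classes come from the \'etale cohomology of projective varieties.
Such classes are known to die on finite covers.
This goes back to Hochster and Huneke (\cite{HH92}, see also \cite{HL07}), and Bhatt proved it for all finite flat commutative group schemes (\cite{Bha12}).
Sannai and Singh obtained generically Galois covers in the setting of local cohomology (\cite{SS12}).
These constructions adjoin roots of additive polynomials or trivialize torsors under $p$-torsion group schemes, and they give no control of wild ramification.
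For function fields, the heart of Theorem~\ref{intro_main} is thus the following statement.

\begin{theorem} \label{intro_alteration}
 Let~$X$ be an integral proper $k$-scheme and $\alpha\in H^i_{\et}(X,\Z/p)$ with $i\ge 1$.
 Then~$\alpha$ vanishes on an alteration $Y\to X$ such that $k(Y)|k(X)$ is separable and tamely ramified at every valuation over~$k$.
\end{theorem}

The proof compares how far wild inertia moves different elements.
It moves a high $p$-power very little, whereas powers prime to~$p$ preserve the relative displacement.
In Section~\ref{equations-sec} this gives a supply of equations of $p$-power degree with tame roots.
The idea of controlling ramification by combining separable polynomials with $p$-th powers is not new, see \cite{Ked05}, \cite{SS12} and, for tame morphisms of curves, \cite{SY20}.

In Section~\ref{cochains-sec} we express the vanishing of a class by equations for \v{C}ech cochains, in the manner of \cite{HH92} and \cite{HL07}.
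Frobenius acts on the solutions.
It contracts the orbits of wild inertia but increases pole orders.
In Section~\ref{poles-sec} we construct a correspondence that brings arbitrary pole orders down to a fixed bound and is H\"older continuous with a fixed exponent.
The required covering is a scheme of fixed points of the composite of the two.
It is studied in Section~\ref{asphericity-sec}.

\section{Preliminaries}

Throughout, $k$ is a field of characteristic $p>0$.
Valuations are trivial on~$k$, may have any rank, and are written multiplicatively.
We set $\wp(f)=f^p-f$.
For a power $Q\ge p$ of~$p$ we write
\[
 f^{[Q]} = f+f^p+\ldots+f^{Q/p}, \qquad \text{so that} \qquad \wp(f^{[Q]})=(\wp f)^{[Q]}=f^Q-f.
\]

A \emph{tame covering} is a surjective finite \'etale morphism whose residue field extensions are tamely ramified at every valuation.
We write $H^i_t(X,-)$ for the cohomology of the tame site $(X/k)_t$, and $H^i_t(R,-)$ if $X=\Spec R$.
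The following facts will be used.

\begin{enumerate}[(T1)]
 \item For noetherian~$X$, the locally constant sheaves of nonempty finite sets on $(X/k)_t$ are the sheaves represented by tame coverings (\cite{HS21}, \S 5).
 \item We have $H^i_t(X,\Z/n)=H^i_{\et}(X,\Z/n)$ if~$n$ is prime to~$p$ or if~$X$ is proper over~$k$ (\cite{HS21}, Propositions~8.1 and~8.2).
 \item Tame cohomology with constant coefficients turns cofiltered limits of affine $k$-schemes into colimits (\cite{HS21}, \S 4).
 \item If~$U$ is open and dense in a projective $k$-scheme~$\bar{U}$, then
 \[
  H^i_t(U,\Z/p)=\varinjlim_W H^i_{\et}(W,j_*\Z/p).
 \]
 Here~$W$ runs through the blowups of~$\bar{U}$ with center outside~$U$ and $j:U\to W$ is the inclusion (\cite{MRS26}, Theorems~1 and~4).
\end{enumerate}

\begin{lemma} \label{from_projective}
 Let~$R$ be a reduced ring essentially of finite type over~$k$.
 Every class in $H^i_t(R,\Z/p)$ is the pullback of a class in $H^i_{\et}(W,\Z/p)$ along a morphism from $\Spec R$ to a projective $k$-scheme~$W$.
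\end{lemma}

\begin{proof}
 By (T3) the class comes from a reduced affine scheme~$U$ of finite type, to which we apply (T4).
 The integral closure $\nu:W'\to W$ of~$W$ in~$U$ is finite and its formation commutes with \'etale base change.
 Hence $j_*\Z/p=\nu_*\Z/p$, and the class comes from~$W'$.
\end{proof}

Now let~$R$ be a $k$-algebra and~$B$ an $R$-algebra.
By a \emph{point} of~$B$ we mean a homomorphism from~$B$ to an algebraically closed valued field~$\Omega$ that is algebraic over the fraction field~$F$ of the image of~$R$.
We identify elements of~$B$ with their images in~$\Omega$.
The value group of~$\Omega$ is divisible, so rational powers of values make sense.
The wild inertia group of the point is
\[
 \Gamma=\{\sigma\in\Aut(\Omega|F) \mid |\sigma y-y|<|y| \text{ for all } y\in\Omega^{\times}\}.
\]
It acts by isometries and has finite orbits.
We define the \emph{displacement} of $y\in\Omega$ as
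\[
 \Delta(y)=\max_{\sigma\in\Gamma}|\sigma y-y|.
\]

\begin{lemma} \label{displacement}
 The displacement has the following properties.
 \begin{enumerate}[(i)]
  \item $\Delta$ is an ultrametric seminorm on the $F$-vector space~$\Omega$ that vanishes on~$F$, and $\Delta(yz)\le\max(|y|\Delta(z),|z|\Delta(y))$.
  \item $\Delta(y)<|y|$ for $y\ne 0$.
  \item $\Delta(y^p)=\Delta(y)^p$, and $\Delta(y^m)=|y|^{m-1}\Delta(y)$ for $m\ge 2$ prime to~$p$.
  \item A faithfully flat finite \'etale $R$-algebra~$B$ defines a tame covering if and only if~$\Delta$ vanishes on~$B$ at every point.
 \end{enumerate}
\end{lemma}

\begin{proof}
 Assertions (i), (ii) and the first half of (iii) are immediate.
 For the second half write $\sigma y=y(1+z)$ with $|z|<1$ and note that $|(1+z)^m-1|=|z|$.
 Assertion (iv) holds because a finite separable extension of~$F$ inside~$\Omega$ is tame if and only if it is fixed by~$\Gamma$ (see \cite{EP05}, \S 5.3).
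\end{proof}

\section{Equations with tame roots} \label{equations-sec}

From now on we put $m=2$ if~$p$ is odd and $m=3$ if $p=2$.
In this section we work at a fixed point, with $F$, $\Omega$ and~$\Delta$ as above.
We first show that a Kummer polynomial cannot shrink displacements by much.

\begin{lemma} \label{kummer}
 Let $\rho>0$ and $0\le\eta\le 1$ be values and let $y,\gamma\in\Omega$.
 Set $S=\max(\rho,|\gamma|)$ and $z=(y+\gamma)^m-\gamma^m$.
 If $|y|\le\rho$ and $\Delta(\gamma)\le\eta S$, then $|z|\le\rho S^{m-1}$ and
 \[
  \Big(\frac{\Delta(y)}{\rho}\Big)^m\le\max\Big(\frac{\Delta(z)}{\rho S^{m-1}},\eta\Big).
 \]
\end{lemma}

\begin{proof}
 The bound for~$|z|$ is clear.
 Put $\varepsilon=\Delta(y)/\rho<1$.
 We may assume that $\varepsilon^m>\eta$, and so $\varepsilon>\eta$.

 Suppose that $|\gamma|\le\rho$.
 Then $\Delta(y+\gamma)=\varepsilon\rho$, and hence $|y+\gamma|>\varepsilon\rho$.
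 Lemma~\ref{displacement} gives
 \[
  \Delta((y+\gamma)^m)\ge\varepsilon^m\rho^m>\eta\rho^m\ge\Delta(\gamma^m).
 \]
 Therefore $\Delta(z)\ge\varepsilon^m\rho^m$.

 Suppose now that $|\gamma|>\rho$.
 In the binomial expansion of~$z$ the term $m\gamma^{m-1}y$ has displacement exactly $\varepsilon\rho S^{m-1}$, because $\eta<\varepsilon$.
 The other terms have displacement at most $\varepsilon\rho^2S^{m-2}$, which is smaller.
 Therefore $\Delta(z)=\varepsilon\rho S^{m-1}$.
\end{proof}

We will compose polynomials of the form
\[
 \varphi_{\tau}(T)=\frac{(1+\tau T)^m-1}{\tau}=mT+\ldots+\tau^{m-1}T^m\in\F_p[\tau,T].
\]

\begin{proposition} \label{roots}
 Let $\tau_1,\ldots,\tau_s\in F^{\times}$ and $\kappa\in k^{\times}$.
 Let $\mu\ge m^{s+1}$ be an integer and $Q\ge 2\mu$ a power of~$p$.
 Set
 \[
  \Phi=\varphi_{\tau_s}\circ\ldots\circ\varphi_{\tau_1},\qquad G=\prod_j\max(1,|\tau_j|),\qquad g=G^{1/Q},
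 \]
 and let~$H$ be a value with $1\le H\le G$.
 Suppose that $x,\beta,\gamma,\theta\in\Omega$ satisfy
 \begin{equation} \label{basic_equation}
  x^Q+\Phi\big(\kappa^{m-1}((x+\gamma)^m-\gamma^m+\beta)\big)=\theta
 \end{equation}
 and that for some value $\lambda\ge 1$ we have
 \[
  |\theta|\le\lambda G,\qquad |\gamma|\le\lambda\max(g,H),\qquad |\beta|\le\lambda gH^{m-1}.
 \]
 \begin{enumerate}[(i)]
  \item Then $|x|\le\lambda g^{4\mu}$.
  \item Assume that $\lambda=1$, and that $|\gamma|=H$ in case $H>g$.
  If $0\le\eta\le 1$ and
  \[
   \Delta(\theta)\le\eta G,\qquad \Delta(\gamma)\le\eta\max(g,H),\qquad \Delta(\beta)\le\eta gH^{m-1},
  \]
  then $\Delta(x)\le\eta^{1/\mu}g^{4\mu}$.
 \end{enumerate}
\end{proposition}

What matters for us is that the exponent $1/\mu$ does not depend on~$Q$.

\begin{proof}
 For a value~$\rho$ define
 \[
  \rho_0=\rho\max(\rho,H)^{m-1},\qquad \rho_j=\rho_{j-1}\max(1,|\tau_j|\rho_{j-1})^{m-1},\qquad L(\rho)=\rho_s.
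 \]
 The function~$L$ is the maximum of finitely many monomials $c_j\rho^j$ with $1\le j\le\mu$.
 For $\rho\ge 1$ it satisfies
 \[
  G\le L(\rho)\le(\rho HG)^{\mu}\le\rho^{\mu}G^{2\mu}.
 \]
 We choose $\rho=\max_j c_j^{1/(Q-j)}$.
 Then $\rho\ge 1$ and $\rho^Q=L(\rho)$.
 As $Q\ge 2\mu$, it follows that
 \[
  g\le\rho\le g^{4\mu}.
 \]
 Denote by~$z$ the argument of~$\Phi$ in (\ref{basic_equation}).

 Suppose that $|x|=\xi\rho$ with $\xi>\lambda$.
 Then $|z|\le\xi^m\rho_0$, and hence $|\Phi(z)|\le\xi^{\mu}L(\rho)<|x|^Q$.
 We also have $|\theta|<|x|^Q$, which contradicts (\ref{basic_equation}).
 Thus $|x|\le\lambda\rho$, and (i) follows.

 In the situation of (ii) we have $|x|\le\rho$, $\max(\rho,|\gamma|)=\max(\rho,H)$, $|z|\le\rho_0$ and $\Delta(\beta)\le\eta\rho_0$.
 Put $\varepsilon=\Delta(x)/\rho<1$.
 By Lemma~\ref{kummer},
 \[
  \varepsilon^m\le\max(\Delta(z)/\rho_0,\eta).
 \]
 Since $\varphi_{\tau}(y)=\tau^{m-1}((y+\tau^{-1})^m-\tau^{-m})$, the same lemma applies, with $\eta=0$, to each factor of~$\Phi$.
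 Together with (\ref{basic_equation}) this yields
 \[
  \Big(\frac{\Delta(z)}{\rho_0}\Big)^{m^s}\le\frac{\Delta(\Phi(z))}{L(\rho)}=\frac{\Delta(\theta-x^Q)}{\rho^Q}\le\max(\varepsilon^Q,\eta).
 \]
 Hence $\varepsilon^{\mu}\le\max(\varepsilon^Q,\eta)$.
 As $\varepsilon<1$ and $Q>\mu$, we conclude that $\varepsilon^{\mu}\le\eta$.
\end{proof}

\section{Integral cochains} \label{cochains-sec}

Until the end of Section~\ref{construction-sec} we assume that~$k$ is infinite and that~$R$ is a reduced semilocal ring essentially of finite type over~$k$.

Let $t_1,\ldots,t_r$ be units of~$R$.
A \emph{cell} is an element~$I$ of $\{+,-,0\}^r$, and its degree is the number of entries equal to~$0$.
The \emph{coordinates} of~$I$ are the~$t_j$ with $I_j\in\{+,0\}$ together with the~$t_j^{-1}$ with $I_j\in\{-,0\}$.
Thus the cells index the standard affine charts of $(\P^1)^r$ and their intersections.

For an $R$-algebra~$B$ let $(\cC^{\bullet}(B),\delta)$ be the $r$-fold tensor power over~$B$ of the complex
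\[
 B\oplus B\longrightarrow B,\qquad (f_+,f_-)\mapsto f_+-f_-,
\]
placed in degrees~$0$ and~$1$.
A cochain $f\in\cC^i(B)$ has one component $f_I\in B$ for each cell~$I$ of degree~$i$.
The complex is obtained by base change from a complex of $\F_p$-vector spaces which is exact in positive degrees.
In particular, $\delta$ commutes with the componentwise action of~$\wp$.

For $n=(n_1,\ldots,n_r)$ with $n_j\ge 0$ we define a function on the points of~$B$ by
\[
 \omega_I(n)=\prod_{I_j\in\{+,0\}}\max(1,|t_j|)^{n_j}\prod_{I_j\in\{-,0\}}\max(1,|t_j|^{-1})^{n_j}.
\]
A single number~$n$ stands for $(n,\ldots,n)$.
For a cochain, or a pair of cochains, we set
\[
 \|f\|_n=\max_I\frac{|f_I|}{\omega_I(n)},\qquad \Delta_n(f)=\max_I\frac{\Delta(f_I)}{\omega_I(n)}.
\]
Replacing an entry of~$I$ by~$0$ can only increase $\omega_I(n)$.
So~$\delta$ increases neither $\|\cdot\|_n$ nor~$\Delta_n$.

Suppose that~$B$ is finite over~$R$.
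Let $A_I(B)$ be the integral closure in~$B$ of the $k$-algebra generated by the coordinates of~$I$.
We call a cochain~$f$ \emph{integral} if $f_I\in A_I(B)$ for all~$I$.
This holds if and only if there is an~$n$ such that $\|f\|_n\le 1$ at every point.
Indeed, equations of integral dependence provide such an~$n$, and the converse is the valuative criterion for integrality (\cite{Hub93}, Lemma~3.3).

\begin{lemma} \label{cech}
 Let $\Spec R\to W$ be a morphism to a projective $k$-scheme and $\alpha\in H^i_{\et}(W,\Z/p)$ with $i\ge 2$.
 There are units $t_1,\ldots,t_r$ of~$R$ and integral cochains $a\in\cC^i(R)$, $b\in\cC^{i-1}(R)$ with $\delta a=0$ and $\wp a=\delta b$ that have the following property.
 If~$B$ is a reduced finite $R$-algebra and the equations
 \begin{equation} \label{equations_V}
  \delta c=a,\qquad \wp c-\delta e=b
 \end{equation}
 have a solution in integral cochains $c\in\cC^{i-1}(B)$, $e\in\cC^{i-2}(B)$, then $\Spec B\to W$ factors through a projective $k$-scheme~$Y_B$ on which~$\alpha$ vanishes.
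\end{lemma}

\begin{proof}
 Embed~$W$ in a projective space of positive dimension.
 Since~$k$ is infinite, we can choose homogeneous coordinates~$x_j$ that vanish at no closed point of $\Spec R$.
 Let $t_1,\ldots,t_r$ be the ratios $x_j/x_{j'}$ for $j<j'$.
 Let~$Y_B$ be the integral closure of $(\P^1)^r$ in $\Spec B$.
 It is finite over $(\P^1)^r$, and the preimage of the chart~$I$ is $\Spec A_I(B)$.

 For all~$j$ and~$j'$ the ring $A_I(B)$ contains $x_j/x_{j'}$ or its inverse.
 So for a suitable~$j'$ it contains all the $x_j/x_{j'}$.
 As $A_I(B)\subseteq B$, the resulting morphisms to projective space land in~$W$ and glue to a morphism $Y_B\to W$, functorially in~$B$.

 The complex of integral cochains is an iterated Mayer-Vietoris complex of affine open subsets of~$Y_B$, and hence it computes the cohomology of~$\cO_{Y_B}$.
 By the Artin-Schreier sequence, $H^{\bullet}_{\et}(Y_B,\Z/p)$ is computed by pairs of integral cochains with differential $(f,f')\mapsto(\delta f,\wp f-\delta f')$.
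 We take for $(a,b)$ a cocycle that represents the pullback of~$\alpha$ to~$Y_R$.
\end{proof}

We fix such $t_1,\ldots,t_r$, $a$ and~$b$, as well as an integer $n_0\ge 1$ with $\|(a,b)\|_{n_0}\le 1$ at every point.
Let~$V$ be the affine $R$-scheme of all solutions $u=(c,e)$ of (\ref{equations_V}), integral or not.
If $u\in V(B)$, $w\in\cC^{i-2}(B)$ and $w'\in\cC^{i-3}(B)$, then $(c+\delta w,e+\wp w+\delta w')$ is again in $V(B)$.
We abbreviate $Dw=(\delta w,\wp w)$, and we denote by~$N$ the number of cells of degree $i-2$.

\begin{lemma} \label{properties_V}
 \begin{enumerate}[(i)]
  \item The scheme~$V$ is isomorphic to~$\A^N_R$, and $e:V\to\A^N_R$ is finite.
  \item If~$\Omega$ is an algebraically closed field over~$R$ and $u,u'\in V(\Omega)$, then $u=u'+Dv$ for some $v\in\cC^{i-2}(\Omega)$.
  \item For every power $q\ge p$ of~$p$ the formula $\Fr_q(c,e)=(c^q-b^{[q]},e^q)$ defines an $R$-endomorphism of~$V$.
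 \end{enumerate}
\end{lemma}

\begin{proof}
 Let~$Z^j$ be the module of cocycles of degree~$j$.
 The solutions of $\delta c=a$ form a torsor under~$Z^{i-1}$.
 For such a~$c$ the cochain $\wp c-b$ is a cocycle of positive degree, so the possible~$e$ form a torsor under~$Z^{i-2}$.
 The ranks of these two free modules add up to~$N$.
 The second equation in (\ref{equations_V}) shows that~$c$ is integral over $R[e]$.
 This proves (i).

 For (ii) write $c-c'=\delta v_1$.
 Then $e-e'-\wp v_1$ lies in $Z^{i-2}(\Omega)$.
 This space is defined over~$\F_p$, so~$\wp$ maps it onto itself.
 Hence $e-e'-\wp v_1=\wp v_2$ with $\delta v_2=0$, and we take $v=v_1+v_2$.

 Assertion (iii) follows from $\delta b^{[q]}=a^q-a$ and $\wp b^{[q]}=b^q-b$.
\end{proof}

\section{Reduction of poles} \label{poles-sec}

The constructions of this section take place over $R[\kappa]$ for a variable~$\kappa$.
Its only purpose is to make the final covering \'etale.
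Points of $R[\kappa]$-algebras are always assumed to send~$\kappa$ into~$k^{\times}$.

\begin{definition}
 An \emph{elementary extension} of an $R[\kappa]$-algebra~$B$ is an algebra of the form $B[T]/(T^Q+P(T))$, where~$Q$ is a power of~$p$, $\deg P<Q$, and~$P$ is congruent modulo~$\kappa$ to a linear polynomial with leading coefficient in~$R^{\times}$.
 A \emph{tower} is a finite sequence of elementary extensions.
\end{definition}

We set
\[
 \mu=m^{2r+1},\qquad h=\mu^{2r},\qquad \Lambda=8p^2m\mu^2,\qquad n_*=\Lambda^rn_0.
\]
Our goal is the following proposition.
Note that~$n_*$ and~$h$ do not depend on~$n$.

\begin{proposition} \label{reduction}
 Let~$B$ be an $R[\kappa]$-algebra, $u\in V(B)$, and $n\ge n_0$ an integer.
 There are a tower $B\to B'$, an element $u'\in V(B')$ and an integer $C\ge 1$ such that the following holds at every point of~$B'$.
 Put $\lambda=\max(1,\|u\|_n)$ and $\eta=\Delta_n(u)$.
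 \begin{enumerate}[(i)]
  \item We have $\|u'\|_{n_*}\le\lambda^C$.
  \item If $\lambda=1$, then $\Delta_{n_*}(u')\le\eta^{1/h}$.
  \item If $\lambda=1$ and $\eta=0$, then~$\Delta$ vanishes on all the roots adjoined in the tower.
 \end{enumerate}
\end{proposition}

\subsection{Notation for the proof}

We modify~$u$ in $2r$ steps, two for each of the units~$t_l$.
The functions~$\lambda$ and~$\eta$ always refer to the original~$u$ and~$n$.
Note that $\eta\le 1$ wherever $\lambda=1$.

After the $\nu$-th step, an element~$f$ is said to be \emph{controlled} by a function~$g$ on a set of points if two conditions hold on that set.
First, $|f|\le\lambda^Cg$ for some constant~$C$.
Second, $\Delta(f)\le\eta^{1/\mu^{\nu}}g$ wherever $\lambda=1$.
If no set is mentioned, all points are meant.
A cochain has \emph{order} $n=(n_1,\ldots,n_r)$ if each component~$f_I$ is controlled by $\omega_I(n)$.
At the start, $u$ has order $(n,\ldots,n)$.

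Elements of $R[\kappa]$ are controlled by their absolute values.
If~$f$ and~$f'$ are controlled by~$g$ and~$g'$, then $f+f'$ is controlled by $\max(g,g')$ and~$ff'$ by~$gg'$.
So~$\delta$ preserves orders and~$\wp$ multiplies them by~$p$.
In the $\nu$-th step we apply Proposition~\ref{roots} with a power of~$\lambda$ in place of~$\lambda$ and with $\eta^{1/\mu^{\nu-1}}$ in place of~$\eta$.
Its conclusion then says that~$x$ is controlled by~$g^{4\mu}$.

For a cell~$I$ and a tuple~$n$ of positive integers let~$\Phi_{I,n}$ be the composite, in any order, of the~$\varphi_{\tau}$ with $\tau=\kappa t_j^{\pm n_j}$, where~$t_j^{\pm 1}$ runs through the coordinates of~$I$.
It has at most~$2r$ factors, and the value~$G$ attached to it in Proposition~\ref{roots} is $\omega_I(n)$.
We set
\[
 P_{I,n}=\Phi_{I,n}\circ\varphi_{\kappa}.
\]
This is a polynomial over $\F_p[\kappa]$ in~$T$ and the above~$t_j^{\pm n_j}$, of degree at most~$\mu$ in each of them.
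The equation $x^Q+P_{I,n}(x)=\theta$ is the case $\gamma=\kappa^{-1}$, $\beta=0$, $H=1$ of (\ref{basic_equation}).

Now fix an index~$l$ and write
\[
 t=t_l,\qquad E=\max(|t|,|t|^{-1}),\qquad E_+=\max(1,|t|).
\]
A cell~$J$ in the other $r-1$ directions gives three cells $J^+$, $J^-$ and~$J^0$.
Accordingly, a cochain is a triple $(f_+,f_-,f_0)$ of cochains in the other directions.
After changing the signs of some components we have
\[
 \delta(f_+,f_-,f_0)=(\partial f_+,\ \partial f_-,\ f_+-f_--\partial f_0),
\]
where~$\partial$ is the differential in the other directions.
In particular, every solution of (\ref{equations_V}) satisfies
\begin{equation} \label{wall}
 c_+-c_-=\partial c_0+a_0,\qquad e_+-e_-=\wp c_0+\partial e_0-b_0.
\end{equation}
Given~$n$, we write~$\omega_J$ for the product of the factors with $j\ne l$ in $\omega_{J^0}(n)$.
Thus $\omega_{J^0}(n)=\omega_JE^{n_l}$ and $\omega_{J^+}(n)=\omega_JE_+^{n_l}$.
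All orders below have integer entries $\ge n_0$.

\subsection{The two steps}

\begin{lemma} \label{first_step}
 Suppose that $(c,e)\in V(B)$ has order~$n$.
 Then over a tower there is a solution $(c',e')$ of order $2p\mu n$ such that each $e'_{J^0}$ is controlled by $\omega_J^{2p\mu}E$.
\end{lemma}

\begin{proof}
 Choose a power $Q\ge 4\mu^2n_l$ of~$p$.
 For each~$J$ of degree $i-3$ put $P=P_{J^0,n}$ and adjoin a root~$x$ of
 \[
  x^Q+P(x)=e_{J^0}.
 \]
 By Proposition~\ref{roots} it is controlled by $(\omega_JE^{n_l})^{4\mu/Q}$.
 Hence $x,x^2,\ldots,x^{\mu}$ are controlled by $\omega_JE$, and $y_J=x^{[Q]}$ is controlled by $\omega_{J^0}(2\mu n)$.

 We sort the terms of~$P$ by the power of~$t$:
 \[
  P=\sum_{j=-\mu}^{\mu}t^{jn_l}P_j.
 \]
 The coefficients of~$P_j$ are bounded by~$\omega_J^{\mu}$, so $P_j(x)$ is controlled by $\omega_J^{\mu+1}E$.
 Set
 \[
  z_{J^+}=\sum_{j>0}t^{jn_l}P_j(x),\qquad z_{J^-}=-\sum_{j<0}t^{jn_l}P_j(x).
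 \]
 For $j>0$ and $|t|\le 1$ we have $|t|^{jn_l}E\le 1$.
 Therefore~$z_{J^+}$ is controlled by $\omega_{J^+}(2\mu n)$.
 Likewise, $z_{J^-}$ is controlled by $\omega_{J^-}(2\mu n)$.
 So the cochains $w=(0,0,y)$ and $w'=(z_+,z_-,0)$ have order $2\mu n$, and
 \[
  (c',e')=(c-\delta w,\ e-\wp w-\delta w')
 \]
 is a solution of order $2p\mu n$.
 Finally,
 \[
  e'_{J^0}=x^Q+P(x)-(x^Q-x)-(z_{J^+}-z_{J^-})=x+P_0(x)
 \]
 is controlled by $\omega_J^{\mu+1}E$.
\end{proof}

\begin{lemma} \label{second_step}
 Suppose that $(c,e)\in V(B)$ has order~$n$ and that each $e_{J^0}$ is controlled by $\omega_JE$.
 Then over a tower there is a solution $(c',e')$ of order~$n'$, where $n'_l=4p\mu n_0$ and $n'_j=4pm\mu n_j$ for $j\ne l$.
\end{lemma}

\begin{proof}
 Fix~$J$ of degree $i-2$ and write $y=c_{J^0}$.
 This element is controlled by $\omega_JE^{n_l}$.
 By (\ref{wall}) we have
 \begin{equation} \label{witness}
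  \wp y=e_{J^+}-e_{J^-}+f,
 \end{equation}
 where $f=(b_0-\partial e_0)_J$ is controlled by $\omega_JE^{n_0}$.

 Choose a power $Q\ge\max(2\mu,mn_l)$ of~$p$.
 Let $\Phi=\Phi_{J^+,\tilde n}$ with $\tilde n_l=Qn_0$ and $\tilde n_j=Qmn_j$ for $j\ne l$, and let $\psi=t^{mn_l}$.
 We will apply Proposition~\ref{roots} with
 \[
  g=\omega_J^mE_+^{n_0},\qquad G=g^Q,\qquad H=\max(1,|\psi|)\le G.
 \]
 Adjoin a root~$x$ of
 \[
  x^Q+\Phi\Big(\frac{(\kappa x+\psi)^m-(\kappa y+\psi)^m+(\kappa y)^m}{\kappa}\Big)=e_{J^+}^{[Q]}.
 \]
 The argument of~$\Phi$ is a polynomial in~$\kappa$ and is congruent to $m\psi^{m-1}(x-y)$ modulo~$\kappa$.
 So this is an elementary extension.

 On the points with $|t|\le 1$ we view the equation as (\ref{basic_equation}) with
 \[
  \gamma=\psi/\kappa,\qquad \beta=\gamma^m-(y+\gamma)^m+y^m,\qquad \theta=e_{J^+}^{[Q]}.
 \]
 Here $H=1$ and $|\gamma|\le 1$, and~$\theta$ is controlled by~$G$.
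 Moreover, $\beta$ is an $\F_p$-linear combination of the $y^j\gamma^{m-j}$ with $0<j<m$, and these are controlled by $\omega_J^j|t|^{(m-j)n_l}\le g$.
 Hence~$x$ is controlled by $g^{4\mu}=\omega_J^{4m\mu}$ on these points.

 On the points with $|t|\ge 1$ we use that $x-y$ satisfies (\ref{basic_equation}) with
 \[
  \gamma=y+\psi/\kappa,\qquad \beta=y^m,\qquad \theta=e_{J^+}^{[Q]}-y^Q=e_{J^-}^{[Q]}-f^{[Q]}-y.
 \]
 The last equality comes from (\ref{witness}), and it shows that~$\theta$ is controlled by~$G$.
 The element~$y$ is controlled by $\omega_JE^{n_l}\le(gH)^{1/m}$.
 So~$\beta$ is controlled by $gH^{m-1}$ and~$\gamma$ by $\max(g,H)$.
 If $\lambda=1$ and $H>g$, then $|y|<H$ and hence $|\gamma|=H$.
 We conclude that $x-y$ is controlled by~$g^{4\mu}$ on these points.

 Put $w_{J^+}=x$.
 Equation (\ref{witness}) is preserved if we exchange~$J^+$ with~$J^-$ and change the signs of~$y$ and~$f$.
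 So the same construction, with~$t^{-1}$ in place of~$t$, gives an element~$w_{J^-}$.
 It is controlled by $\omega_J^{4m\mu}$ where $|t|\ge 1$, and $w_{J^-}+y$ is controlled by $(\omega_J^mE^{n_0})^{4\mu}$ where $|t|\le 1$.

 We do this for all~$J$ and set $w=(w_+,w_-,0)$ and $(c',e')=(c,e)-Dw$.
 Then $e'_0=e_0$, and
 \[
  c'_{J^0}=c_{J^0}-w_{J^+}+w_{J^-}
 \]
 is controlled by $(\omega_J^mE^{n_0})^{4\mu}$ everywhere.
 Now let~$J$ have degree $i-1$ or $i-2$, as appropriate.
 The components $c'_{J^+}$ and $e'_{J^+}$ are controlled by $\omega_J^{4pm\mu}$ where $|t|\le 1$, and so are $c'_{J^-}$ and $e'_{J^-}$ where $|t|\ge 1$.
 On the remaining points, the equations (\ref{wall}) for $(c',e')$ show that these components are controlled by $(\omega_J^mE^{n_0})^{4p\mu}$.
 Thus $(c',e')$ has order~$n'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{reduction}]
 For $l=1,\ldots,r$ we apply Lemma~\ref{first_step} and then Lemma~\ref{second_step}.
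 The $l$-th round replaces the $l$-th entry of the order by a number $\le\Lambda n_0$ and multiplies the other entries by~$\Lambda$.
 After~$r$ rounds every entry is at most~$n_*$.
 Since there were~$2r$ steps, this gives (i) and (ii).
 Each adjoined root is controlled by some function, which gives (iii).
\end{proof}

\section{Asphericity} \label{asphericity-sec}

\subsection{Construction of the covering} \label{construction-sec}

We set $n=4p\mu n_*$ and choose a power $q>h\mu$ of~$p$.
Let $B=\cO(V)[\kappa]$ and let $u=(c,e)\in V(B)$ be the universal solution.
At every point we have
\begin{equation} \label{frobenius}
 \|\Fr_qu\|_{qn}\le\max(1,\|u\|_n)^q,\qquad \Delta_{qn}(\Fr_qu)=\Delta_n(u)^q.
\end{equation}
We apply Proposition~\ref{reduction} to $\Fr_qu$ and the integer~$qn$.
We obtain a tower $B\to B'$, a solution $u'=(c',e')\in V(B')$ and an integer $C\ge 1$ such that at every point
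\begin{equation} \label{growth}
 \|u'\|_{n_*}\le\max(1,\|u\|_n)^C.
\end{equation}
Let~$v$ be a cochain of degree $i-2$ whose components are variables.
We denote by~$B''$ the quotient of $B'[v]$ by the relation
\begin{equation} \label{fixed_point}
 u=u'+Dv.
\end{equation}
Finally, for a power $Q\ge 2p\mu C$ of~$p$ let $Z\subseteq\Spec B''$ be defined by the~$N$ equations
\begin{equation} \label{last}
 v_I^Q+P_{I,Qn_*}(v_I)=-(e'_I)^{[Q]}.
\end{equation}
Since $\wp v=e-e'$ in~$B''$, they can also be written as
\begin{equation} \label{last_bis}
 e_I^{[Q]}+v_I+P_{I,Qn_*}(v_I)=0.
\end{equation}

\begin{lemma} \label{finite_etale}
 For large~$Q$ there is a $\kappa_0\in k^{\times}$ such that the fiber of~$Z$ at $\kappa=\kappa_0$ is finite \'etale and surjective over $\Spec R$.
\end{lemma}

\begin{proof}
 The algebra~$B'$ is finite free over~$B$.
 By Lemma~\ref{properties_V}~(ii) and the relation $\wp v=e-e'$, the morphism $\Spec B''\to\Spec B'$ is surjective and finite.
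 By part~(i) of the same lemma, $B''$ is therefore finite over $R[\kappa][e]$, and its fibers over $R[\kappa]$ have dimension~$N$.

 Choose generators $y_1,\ldots,y_s$ of the $R[\kappa][e]$-module~$B''$.
 Express each $v_I^jy_l$ with $j\le\mu$ in these generators, and let~$d$ bound the total degrees in~$e$ of the coefficients.
 The number~$d$ is independent of~$Q$, and we take $Q>pd$.
 Let~$F_I$ be the left hand side of (\ref{last_bis}).
 Then $(e_I^{Q/p}-F_I)y_l$ is a combination of the generators with coefficients of degree less than~$Q/p$.
 By induction on the degree, $B''$ is generated as a module over $R[\kappa][(F_I)_I]$ by the finitely many elements $y_l\prod_Ie_I^{j_I}$ with $j_I<Q/p$.
 So the~$F_I$ define a finite morphism $\Spec B''\to\A^N_{R[\kappa]}$.
 It is surjective for dimension reasons, and~$Z$ is the preimage of the zero section.
 Hence~$Z$ is finite and surjective over $R[\kappa]$.

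 As $V\cong\A^N_R$, the relation (\ref{fixed_point}) amounts to~$N$ equations.
 So~$Z$ is defined over $R[\kappa]$ by as many equations as variables, and it is \'etale wherever it is unramified.
 Let us compute relative differentials on the locus $\kappa=0$.
 The components of $\Fr_qu$ have differential zero.
 The equations of the tower involve only these components, the earlier roots and elements of $R[\kappa]$, and the same is true of~$u'$.
 Since the extensions are elementary, all the roots have differential zero, and hence so does~$u'$.
 Then (\ref{last}) gives $dv=0$ and (\ref{fixed_point}) gives $du=0$.

 The image in $\Spec R[\kappa]$ of the locus where~$Z$ is not \'etale is thus closed and disjoint from $\kappa=0$.
 It has only finitely many points over each closed point of $\Spec R$.
 Any $\kappa_0\in k^{\times}$ that avoids these points has the required property.
\end{proof}

We fix such~$Q$ and~$\kappa_0$ and denote the fiber by $\Spec R'$.

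\begin{proposition} \label{tame_solution}
 The morphism $\Spec R'\to\Spec R$ is a tame covering, and $u\in V(R')$ is integral.
\end{proposition}

\begin{proof}
 Fix a point of~$R'$ and put $\lambda=\max(1,\|u\|_n)$.
 We first show that $\lambda=1$.
 From $\wp v=e-e'$ and (\ref{growth}) we get $\|v\|_n\le\lambda^C$.
 If $|e_I|>1$, equation (\ref{last_bis}) yields
 \[
  |e_I|^{Q/p}=|v_I+P_{I,Qn_*}(v_I)|\le\big(\lambda^C\omega_I(n)\,\omega_I(Qn_*)\big)^{\mu}.
 \]
 Since $Q\ge 2p\mu C$ and $n=4p\mu n_*$, it follows that $\|e\|_n\le\lambda^{1/2}$.
 The equation $\wp c=\delta e+b$ then gives $\|c\|_n\le\lambda^{1/2}$.
 Hence $\lambda\le\lambda^{1/2}$, that is, $\lambda=1$.
 As the point was arbitrary, $u$ is integral.

 Now put $\varepsilon=\Delta_n(u)$.
 By Lemma~\ref{displacement}~(ii) we have $\varepsilon<1$.
 Proposition~\ref{reduction} and (\ref{frobenius}) show that
 \[
  \|u'\|_{n_*}\le 1,\qquad \Delta_{n_*}(u')\le\varepsilon^{q/h}.
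 \]
 We apply Proposition~\ref{roots} to (\ref{last}), with $g=\omega_I(n_*)$ and $\eta=\varepsilon^{q/h}$.
 It gives $\|v\|_{4\mu n_*}\le 1$ and $\Delta_{4\mu n_*}(v)\le\varepsilon^{q/(h\mu)}$.
 Therefore
 \[
  \varepsilon=\Delta_n(u'+Dv)\le\varepsilon^{q/(h\mu)}.
 \]
 Since $q>h\mu$ and $\varepsilon<1$, this forces $\varepsilon=0$.
 So~$\Delta$ vanishes on~$u$ and on~$v$.
 By Proposition~\ref{reduction}~(iii) it also vanishes on the roots adjoined in the tower.
 These elements generate the $R$-algebra~$R'$, and we conclude with Lemma~\ref{displacement}~(iv).
\end{proof}

\subsection{Proof of the main results}

From here on~$k$ is any field of characteristic~$p$.

\begin{theorem} \label{main}
 Let~$R$ be a reduced semilocal ring essentially of finite type over~$k$, and let~$\mathcal{F}$ be a locally constant sheaf of finite abelian groups on its tame site.
 Then every class in $H^i_t(R,\mathcal{F})$ with $i\ge 1$ vanishes on a tame covering of $\Spec R$.
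 In particular, if $\Spec R$ is connected, it is a tame $K(\pi,1)$.
\end{theorem}

\begin{proof}
 The second assertion follows from the first by taking the colimit of the Hochschild-Serre spectral sequences of all Galois tame coverings.

 The hypotheses on~$R$ are inherited by tame coverings, and a composite of tame coverings is tame.
 By (T1) we may thus assume that~$\mathcal{F}$ is constant.
 By induction on its order we may assume that $\mathcal{F}=\Z/\ell$ for a prime~$\ell$.
 A class of degree one vanishes on the torsor that it defines, so let $i\ge 2$.

 If~$k$ is finite, then $R\otimes_k\bar{k}$ is reduced, semilocal and essentially of finite type over~$\bar{k}$.
 Extensions of the constant field are unramified at all valuations.
 So a tame covering of $R\otimes_k\bar{k}$ is a limit of tame coverings of~$R$.
 By (T3) we may therefore assume that~$k$ is infinite.

 Suppose that $\ell\ne p$.
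 We may assume that~$R$ contains the $\ell$-th roots of unity.
 For a semilocal ring containing an infinite field of characteristic different from~$\ell$, the Galois symbol
 \[
  K_i^M(R)/\ell\longrightarrow H^i_{\et}(R,\mu_{\ell}^{\otimes i})
 \]
 is an isomorphism (\cite{Ker09}, Theorem~7.8, together with \cite{Voe11}).
 By (T2) our class is thus a sum of cup products of Kummer classes of units.
 It vanishes after adjoining $\ell$-th roots of finitely many units, which is a tame covering.

 Suppose that $\ell=p$.
 By Lemma~\ref{from_projective} the class comes from a projective $k$-scheme~$W$.
 We choose $t_1,\ldots,t_r$, $a$ and~$b$ as in Lemma~\ref{cech}.
 Proposition~\ref{tame_solution} provides a tame covering $\Spec R'$ over which (\ref{equations_V}) has an integral solution.
 So the class vanishes on~$Y_{R'}$, and hence on $\Spec R'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro_alteration}]
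 For $i=1$ we take an irreducible component of the torsor defined by~$\alpha$.
 Let $i\ge 2$.
 By Chow's lemma we may assume that~$X$ is projective.
 If~$k$ is finite, we pass to an irreducible component of~$X_{\bar{k}}$ and descend the result to a finite extension of~$k$.
 So we may assume that~$k$ is infinite.
 We apply Lemma~\ref{cech} and Proposition~\ref{tame_solution} with $R=k(X)$ and $W=X$.
 Let~$L$ be one of the fields of which~$R'$ is the product.
 The units~$t_j$ generate $k(X)$ over~$k$, so $Y_L\to X$ is an alteration with function field~$L$.
 It kills~$\alpha$.
\end{proof}

\begin{corollary} \label{cd}
 Let~$K$ be a finitely generated field of transcendence degree~$d$ over a separably closed field~$k$ of characteristic~$p$.
 Then~$G_K^t$ has cohomological dimension~$d$.
 In particular, it is torsion free.
\end{corollary}

\begin{proof}
 The open subgroups of~$G_K^t$ are the groups~$G_L^t$, where $L|K$ is finite and tame at all valuations.
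 For every prime~$\ell$, Theorem~\ref{main} gives $H^i(G_L^t,\Z/\ell)=H^i_t(L,\Z/\ell)$.
 If $\ell\ne p$, this is the Galois cohomology of~$L$.
 It vanishes for $i>d$.
 It is nonzero for $i=d$, as one sees from the symbol of a regular system of parameters at a regular closed point of a model of~$L$.
 If $\ell=p$, then by (T3) and (T4) it is a colimit of cohomology groups of $p$-torsion sheaves on projective $k$-schemes of dimension~$d$.
 These vanish for $i>d$ (\cite{SGA4}, Expos\'e~X, Corollaire~5.2).
\end{proof}

\begin{remark}
 The branch locus of our covering depends on the class to be killed.
 For this reason Theorem~\ref{main} is a statement about local rings.
 We do not know whether a smooth variety has a basis of \emph{open} subsets that are tame $K(\pi,1)$ spaces.
\end{remark}

\end{document}
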